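\documentclass[11pt]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\CP}{\mathbb CP^2}
\newcommand{\bCP}{\overline{\mathbb CP^2}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cD}{\mathcal D}
\newcommand{\cW}{\mathcal W}
\newcommand{\cE}{\mathcal E}

\begin{document}

\title[Minimality of Rational Blow-downs]{Minimality and Kodaira Dimension of Symplectic Rational Blow-downs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We decide when the rational blow-down $M$ of a symplectic $4$-manifold $X$ along an arbitrary collection of Wahl chains is minimal. The case of one $-4$-sphere is due to Dorfmeister. Unless $K_M^2$ or $K_M\cdot\omega_M$ is negative, $M$ is non-minimal exactly when $X$ contains disjoint exceptional spheres whose intersection numbers with the chains satisfy one congruence for each chain and one inequality. If $M$ is not rational or ruled, we find all of its exceptional classes. We also show that rational blow-down never decreases the symplectic Kodaira dimension, as postulated by T.-J. Li, and produces no new manifolds of Kodaira dimension $0$.
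\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

The rational blow-down of Fintushel--Stern \cite{FS} and J. Park \cite{P} replaces a chain of spheres by a rational homology ball. It is a symplectic operation \cite{Sy}, and it is the source of many small exotic $4$-manifolds. To place such a manifold in the classification one needs its minimal model, and hence its exceptional spheres.

For symplectic fiber sums, minimality was settled by Usher \cite{Us} in positive genus and by Dorfmeister \cite{D1} in genus $0$. The essential case of \cite{D1} is the rational blow-down of a single $-4$-sphere $V$. There the result is non-minimal precisely when an exceptional sphere misses $V$, or two disjoint ones each meet $V$ once. In \cite{D2} it is shown that this surgery does not decrease the Kodaira dimension $\kappa$. T.-J. Li \cite[\S3.2.2]{L2} postulated the same for every rational blow-down and asked for a way to determine the change in $\kappa$. H. Park and Shin \cite{PS} proved that a rational blow-down can be a rational manifold only if the original manifold is. For longer chains, minimality has usually been checked in each example by listing Seiberg--Witten basic classes. In this note we treat all chains, and any number of them at once.

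A \emph{Wahl chain} is a linear chain of embedded symplectic spheres, meeting transversely and positively, with squares $-b_1,\dots,-b_l$, where $b_j\ge2$ and
\[
b_1-\cfrac{1}{b_2-\cfrac1{\ddots}}=\frac{p^2}{pq-1},\qquad 0<q<p,\quad \gcd(p,q)=1.
\]
Let $D$ be a disjoint union of Wahl chains in a closed symplectic $4$-manifold $(X,\omega)$, with $r$ spheres in all. Let $(M,\omega_M)$ be the rational blow-down along $D$. For each chain $c$, let $\Delta_c$ be the rational combination of its spheres for which $K_X+\Delta_c$ is orthogonal to all of them, and put $\Delta=\sum_c\Delta_c$. We identify $H_2(M;\Q)$ with the orthogonal complement of the spheres of $D$, and write $A^\perp$ for the projection of a class $A$ to it. Then $K_M=K_X+\Delta$ and
\[
K_M^2=K_X^2+r,\qquad K_M\cdot\omega_M=(K_X+\Delta)\cdot\omega,\qquad b_2(M)=b_2(X)-r.
\]

\begin{definition}
A class $A\in H_2(X;\Z)$ is \emph{balanced} if $\Delta_c\cdot A\in\Z$ for every chain $c$. A \emph{balanced family} of size $k$ consists of pairwise disjoint exceptional spheres $E_1,\dots,E_k\subset X$ such that $A=\sum[E_i]$ is balanced. Its \emph{weight} is $w=\Delta\cdot A$.
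\end{definition}

\begin{theorem}\label{main}
Let $M$ be the rational blow-down of $X$ along $D$.
\begin{enumerate}
\item Suppose $K_M^2<0$ or $K_M\cdot\omega_M<0$. Then $M$ is minimal if and only if either $b_2(M)=1$, or $b_2(M)=2$ and $M\not\cong\CP\#\bCP$.
\item In all other cases $M$ is not rational or ruled. Whenever $M$ is not rational or ruled, it is minimal if and only if $X$ contains no balanced family with $w<k$.
\item Suppose $M$ is not rational or ruled. Let $\mathcal F$ be the set of classes $A^\perp$ of balanced families with $k\le r+1$ and $w=k-1$. The exceptional classes of $M$ are exactly those $x\in\mathcal F$ with $x\cdot y\ge0$ for every $y\in\mathcal F$ of smaller area.
\end{enumerate}
\end{theorem}

Part (1) follows from Liu's classification \cite{Liu} and is included to complete the criterion. For a $-4$-sphere $V$ we have $\Delta=V/2$, and the two configurations of \cite{D1} are balanced families with $(k,w)=(1,0)$ and $(2,1)$. The bound $k\le r+1$ is sharp, and (3) fails for rational $M$; see Section \ref{chains}. In (2) and (3), $X$ itself may be rational, as it is in most constructions of small exotic manifolds. Part (3) determines the canonical class of the minimal model of $M$, and hence $\kappa(M)$.

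\begin{theorem}\label{kod}
Every rational blow-down satisfies $\kappa(M)\ge\kappa(X)$. If $\kappa(X)\ge0$, the minimal models satisfy $K_{M_{\min}}^2\ge K_{X_{\min}}^2$. If $\kappa(M)=0$, then $M$ is diffeomorphic to a (possibly trivial) blow-up of the Enriques surface, or $\kappa(X)=0$ and $M$ is diffeomorphic to one of $X_{\min}$.
\end{theorem}

Section \ref{pre} collects the tools, and Section \ref{chains} treats the homology of the surgery and gives examples. In Section \ref{mmp} we run a minimal model program for $(X,D)$. Its steps are the flips of Koll\'ar--Mori \cite{KM}, Mori \cite{Mo} and Hacking--Tevelev--Urz\'ua \cite{HTU}. Complex geometry is used only near a configuration of spheres, so $X$ need not be K\"ahler. The theorems are proved in Sections \ref{min} and \ref{kodsec}.

Flips have been used in symplectic topology before, notably in \cite{CPS,EU}, and the simplest one is \cite[Lemma 5.1]{G}. For algebraic smoothings, the balanced family made of two spheres at the two ends of a chain appears in \cite[\S2.4]{Ur}, where it is credited to Hacking and Prokhorov. The inequality in Theorem \ref{kod} is a symplectic analogue of the lower semicontinuity of plurigenera in algebraic degenerations.

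\section{Preliminaries\label{pre}}

\subsection{Notation}

Symplectic $4$-manifolds $V$ are closed and connected, and we identify $H_2(V)$ with $H^2(V)$. Put $d(A)=A^2-K_V\cdot A$. A \emph{$J$-curve} is the image of a simple $J$-holomorphic map from a closed connected Riemann surface.

A \emph{divisor of spheres} is a finite union of embedded symplectic spheres which meet positively and $\omega$-orthogonally, without triple points. It admits an \emph{adapted} almost complex structure, that is, a compatible $J$ making every component holomorphic. Any other embedded $J$-holomorphic sphere can be added to the divisor after a small isotopy, and in the same way we may assume that $D$ is a divisor of spheres (\cite[Lemma 2.3]{G}, \cite{LU}). The total transform of a divisor of spheres under the blow-up of a node is again one.

We use the following standard fact. Let $S$ be a negative definite set of components. A combination of its members which pairs non-positively with each of them has non-negative coefficients.

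\subsection{Minimality of 4-Manifolds}

An exceptional sphere is an embedded symplectic sphere of square $-1$, and its class is an exceptional class. The class $E$ of a smoothly embedded $-1$-sphere is exceptional as soon as $K_V\cdot E=-1$ \cite{T,L0,LL2}. Distinct exceptional classes intersect non-negatively, and pairwise orthogonal ones have disjoint representatives.

We have $\kappa(V)=-\infty$ exactly when $V$ is rational or ruled. Otherwise $V$ has finitely many exceptional classes $e_j$, and they are pairwise orthogonal \cite{Mc}. The class
\[
P_V=K_V-\sum e_j\in H_2(V;\Q)
\]
is the canonical class of the minimal model. It satisfies $P_V^2\ge0$, and $P_V\cdot\omega>0$ unless $P_V=0$ \cite{T,Liu,L1}. Then $\kappa(V)$ is $0$ if $P_V=0$, is $2$ if $P_V^2>0$, and is $1$ otherwise.

\subsection{Seiberg--Witten Invariants}

We take all Seiberg--Witten invariants mod $2$. If $b^+=1$ we use the chamber of Taubes' perturbation. It depends only on the \emph{forward cone}, the component of $\{x^2>0\}$ containing $\omega$. A class $A$ determines a spin$^c$ structure $\mathfrak s_A$ with $c_1=-K_V+2A$ and expected dimension $d(A)$. Call $A$ a \emph{Gromov class} if $SW(\mathfrak s_A)\ne0$. We need the following results of \cite{T,LL1}.
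\begin{itemize}
\item For every compatible $J$, a Gromov class is a sum of $J$-curves with non-negative multiplicities.
\item The following are Gromov classes: sums of pairwise orthogonal exceptional classes, $K_V$ if $b^+>1$, the line in $\CP$, and the fiber of an $S^2$-bundle. Gromov classes remain so after blowing up.
\end{itemize}

\begin{theorem}[{\cite{FS,P}, \cite[Thm. 1]{Mi}}]\label{glue}
Let $Z\cup N$ and $Z\cup N'$ be closed oriented $4$-manifolds with $b^+\ge1$. Suppose that the components of $N$ and $N'$ are negative definite with $b_1=0$, and that each is bounded by a lens space or by $S^3$. Two spin$^c$ structures on these manifolds which agree on $Z$, and which both have non-negative expected dimension, have the same invariant. If $b^+=1$, the chambers are matched through $Z$.
\end{theorem}

\begin{lemma}\label{nef}
Let $\kappa(V)\ge0$, and let $n\in H_2(V;\Q)$ pair non-negatively with every Gromov class. If $b^+=1$, suppose also that $n$ lies in the closed forward cone. Then $K_V\cdot n\ge0$.
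\end{lemma}

\begin{proof}
If $b^+>1$, then $K_V$ is a Gromov class. If $b^+=1$, then $P_V$ lies in the closed forward cone, so $P_V\cdot n\ge0$. Also $e_j\cdot n\ge0$ for all $j$.
\end{proof}

\subsection{Flips}

Contracting a holomorphic Wahl chain gives a \emph{Wahl singularity}. Its standard $\Q$-Gorenstein smoothing is
\begin{equation}\label{std}
\{xy=z^p+t\}/\mu_p,\qquad\text{with weights }(1,-1,q)\text{ on }(x,y,z).
\end{equation}
The total space is $\mathbb C^3/\mu_p$, and the Milnor fiber is the rational ball used in the rational blow-down. Every orientation preserving diffeomorphism of its boundary extends over it \cite{P}, so the gluing is unambiguous. The next lemma is the usual patching argument, compare \cite[\S11]{KM}.

\begin{lemma}\label{patch}
Let $W$ be a normal complex surface with Wahl singularities, all lying in a compact analytic set $Z$ of dimension at most one. Then a neighborhood of $Z$ has a smoothing which is given by \eqref{std} near the singular points.
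\end{lemma}

\begin{proof}
Cut $Z$ along a small circle on each branch through a singular point. Each circle has a Stein neighborhood in the total space of \eqref{std} on which $t$ is a submersion. There $\partial/\partial t$ lifts to a holomorphic vector field, whose flow trivializes the family near the circle. Use these trivializations to glue the local smoothings to the product family on a thin neighborhood of the rest of $Z$.
\end{proof}

The following local statement summarizes \cite{KM,Mo,HTU}; see \cite[\S5]{HTU}, \cite[\S2.4]{Ur} and \cite[\S2]{UV}.

\begin{theorem}\label{flip}
Let $W$ be a normal complex surface with Wahl singularities. Let $C\subset W$ be a compact irreducible curve with $C^2<0$ and $K_W\cdot C<0$, and let $W\to Y$ contract $C$ to a point $y$. Then $y$ is smooth or a cyclic quotient singularity. For any $\Q$-Gorenstein smoothing $\cW$ of a neighborhood of $C$, the contraction extends to a morphism $\cW\to\mathcal Y$, and one of the following holds.
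\begin{itemize}
\item \emph{Divisorial case.} The point $y$ is smooth or a Wahl singularity, and $\mathcal Y$ is a $\Q$-Gorenstein smoothing of $Y$. The morphism blows down one $-1$-curve in each nearby fiber.
\item \emph{Flip.} The morphism contracts only $C$. There is a partial resolution $W^+\to Y$ with Wahl singularities and a single exceptional curve $C^+$, with $K_{W^+}\cdot C^+>0$. It extends to a morphism $\cW^+\to\mathcal Y$ contracting only $C^+$, where $\cW^+$ is a $\Q$-Gorenstein smoothing of $W^+$. The minimal resolution of $W^+$ arises from that of $Y$ by successively blowing up nodes of the exceptional locus.
\end{itemize}
Which case occurs, and which nodes are blown up, is computed by Mori's algorithm from the weighted dual graph of $C$ and the chains that it meets. In particular, it does not depend on the smoothing.
\end{theorem}

\section{Rational Blow-downs along Wahl Chains\label{chains}}

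Let $N_c$ be a regular neighborhood of the chain $c$, and let $B_c$ be the rational ball replacing it. Write $N$ and $B$ for the unions over all chains. The coefficients of $\Delta_c$ lie in $(0,1)\cap\frac1p\Z$, and the first is $1-q/p$.

\begin{lemma}\label{bal}
For $A\in H_2(X;\Z)$, let $\partial A\in H^2(\partial N_c)\cong\Z/p^2$ be its restriction. The following are equivalent: $\Delta_c\cdot A\in\Z$; $\;p\,\partial A=0$; $\;\partial A$ extends over $B_c$.
\end{lemma}

\begin{proof}
The image of $H^2(B_c)$ is the subgroup of order $p$, which is its own annihilator under the linking form. The description of $\Delta_c$ shows that $\partial K_X$ has order $p$, so it generates this subgroup. The linking number of $\partial K_X$ and $\partial A$ is $\pm\Delta_c\cdot A$ mod $\Z$.
\end{proof}

\begin{lemma}\label{short}
If a spin$^c$ structure on $\partial N$ extends over $B$, then the maximum of $c_1^2$ over its extensions to $N$ is $-r$. Consequently, if $A$ is balanced, then $d(A+z)\le d(A^\perp)$ for every integer combination $z$ of the spheres of $D$, with equality for some $z$.
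\end{lemma}

\begin{proof}
The maximum of $(c_1^2+r)/4$ is the sum of the correction terms of the boundary components \cite[Cor. 1.5]{OS2}. These vanish because the structure extends over rational balls \cite{OS1}.

If $A$ is balanced, then $\mathfrak s_A|_{\partial N}$ extends over $B$, since the canonical structure and $\partial A$ both do. Its extensions to $N$ are the restrictions of the structures $\mathfrak s_{A+z}$, and $4\bigl(d(A+z)-d(A^\perp)\bigr)=c_1(\mathfrak s_{A+z}|_N)^2+r$.
\end{proof}

\begin{cor}\label{descend}
If $A$ is the class of a balanced family, then $A^\perp$ is a Gromov class of $M$, and $K_M\cdot A^\perp=w-k$.
\end{cor}

\begin{proof}
The class $A$ is a Gromov class with $d(A)=0$. The restriction of $\mathfrak s_A$ to $X\setminus N$ extends over $M$, with expected dimension $d(A^\perp)\ge0$. Now apply Theorem \ref{glue}. Finally, $(K_X+\Delta)\cdot A=-k+w$.
\end{proof}

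The following examples illustrate Theorem \ref{main}. In the first two we assume $\kappa(X)\ge0$, so that $\kappa(M)\ge0$ by Theorem \ref{kod}.

\begin{example}
Let $D$ be the chain $(p+2,2,\dots,2)$, so $r=p-1$. Suppose that $X$ has exactly $m$ exceptional classes, each meeting the first sphere once and missing the others. Any $k$ of them have weight $k(p-1)/p$, so $M$ is minimal if and only if $m<p$. Thus $M$ can be minimal although $K_X+\Delta$ is negative on exceptional spheres of $X$.

The case $m=p$ arises from a chain of $p-1$ spheres of square $-2$ in a minimal elliptic surface, by blowing up $p$ points on the first sphere. Hence the bound $k\le r+1$ cannot be lowered.
\end{example}

\begin{example}
Let $D$ consist of two $-4$-spheres $V_1,V_2$. Suppose that the only exceptional classes are $E_1,E_2$, with $E_i\cdot V_j=\delta_{ij}$. Their total weight is $1$, but no family is balanced, so $M$ is minimal. If there is a third exceptional class meeting both $V_i$ once, then the three form a balanced family of weight $2$, and $M$ is not minimal.
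\end{example}

\begin{example}
Let $X=\CP\#10\,\bCP$, and let $V$ be a symplectic $-4$-sphere in the class $3H-2E_1-E_2-\dots-E_{10}$, obtained from a nodal cubic. Since $E_{10}$ meets $V$ once, $M\cong\CP\#9\,\bCP$ by \cite[Lemma 5.1]{G}. The class $A=3H-E_1-\dots-E_9+E_{10}$ is orthogonal to $V$ and has $A^2=K_X\cdot A=-1$. In $\CP\#9\,\bCP$ every such class is exceptional.

A family projecting to $A$ would have class $A+mV$ with $0=d(A+mV)=-4m^2-2m$. So $m=0$, and $A$ would be exceptional in $X$. This contradicts $A\cdot E_{10}=-1$. Hence Theorem \ref{main}(3) does not extend to rational $M$.
\end{example}

\section{A Minimal Model Program\label{mmp}}

\subsection{Wahl Sets}

Let $(\tilde X,\tilde\omega)$ be a blow-up of $X$ and let $\cD\subset\tilde X$ be a divisor of spheres. A neighborhood $\tilde U$ of $\cD$ is a plumbing of disc bundles. By plumbing holomorphic line bundles we give it a complex structure in which $\cD$ is a normal crossing curve. This structure need not be related to $\tilde\omega$. By adjunction, its canonical class agrees with $K_{\tilde X}$ on the components of $\cD$.

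Call a set $S$ of components of $\cD$ a \emph{Wahl set} if it is negative definite and contracting it in $\tilde U$ gives a surface $W_S$ with only Wahl singularities. Some connected components of $S$ may contract to smooth points. We attach the following data to $S$.
\begin{itemize}
\item The closed smooth manifold $M_S$. It is obtained from $\tilde X$ by replacing a neighborhood of each connected component of $S$ by the corresponding rational ball or $4$-ball. Thus $H_2(M_S;\Q)=S^\perp$. If $b^+=1$, its forward cone is that of the projection of $\tilde\omega$.
\item The projection $K_S=K_{\tilde X}+\Delta_S$ of $K_{\tilde X}$ to $S^\perp$. Here $\Delta_S$ is supported on $S$. Its coefficients are the negatives of the discrepancies over $W_S$, so they are less than $1$.
\item The total exceptional divisors $G_a$ of the map from $\tilde U$ to the minimal resolution of $W_S$. They are effective and supported on $S$, and their classes are pairwise orthogonal exceptional classes. We have
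\begin{equation}\label{theta}
K_S=K_{\tilde X}-\sum G_a+\Theta_S,
\end{equation}
where $\Theta_S$ is effective, supported on $S$, and orthogonal to every $G_a$. It is the pull-back of the divisors $\Delta_c$ of the singular points of $W_S$.
\end{itemize}
Blowing up a node of $\cD$ and adding the new sphere to $S$ does not change $W_S$, $M_S$ or $K_S$.

\subsection{Steps}

Let $C\notin S$ be a component of $\cD$ with $K_S\cdot C<0$, whose projection to $S^\perp$ has negative square. Theorem \ref{flip} applies to its image in $W_S$. In the divisorial case put $S'=S\cup\{C\}$.

In the flipping case we first blow up nodes of $\cD$, so that $\tilde U$ dominates the minimal resolution of $W_S^+$. This is possible because each node blown up in Theorem \ref{flip} has either been blown up already in $\tilde U$, or is a node of $\cD$. The new spheres are added to $S$ and to all Wahl sets constructed earlier. Then we put $S'=(S\cup\{C\})\setminus\{C^+\}$.

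In both cases $S'$ is a Wahl set, and we call the passage from $S$ to $S'$ a \emph{step}. It depends only on the weighted dual graph of $\cD$, and it remains a step when $\cD$ is enlarged.

Start from the Wahl set $S_0$ consisting of the transforms of the spheres of $D$ and the exceptional curves of $\tilde X\to X$, so that $M_{S_0}=M$. For a sequence of steps $S_0,S_1,\dots$ we write $W_i,M_i,K_i,\Delta_i,\Theta_i$ for the associated data.

\begin{lemma}\label{steps}
Suppose that $s$ of the first $i$ steps are divisorial.
\begin{enumerate}
\item There is a diffeomorphism $M\cong M_i\#s\,\bCP$, respecting forward cones, under which $K_M=K_i+e_1+\dots+e_s$. Here $e_1,\dots,e_s$ are generators of the summands $\bCP$, and they are exceptional classes of $M$.
\item If $x$ is a Gromov class of $M$, then its component in $H_2(M_i;\Q)$ is the projection to $S_i^\perp$ of a Gromov class of $\tilde X$.
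\item Every sequence of steps is finite, even if $\cD$ is enlarged along the way.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Consider one step $S\to S'$. The link of $y$ splits $M_S$ and $M_{S'}$ into a common outer part and an inner part. The inner parts are the general fibers of the smoothings in Theorem \ref{flip}, which exist by Lemma \ref{patch}. These fibers are isomorphic, or differ by one blow-up, and the map between them is the identity near the link. The smoothings are $\Q$-Gorenstein, so $K_S$ and $K_{S'}$ restrict to the canonical classes of the fibers. On the outer part they agree.

The projection of $\tilde\omega$ to $(S\cup\{C\})^\perp$ is carried by the outer part and lies in both forward cones. Now use induction on $i$. Each $e_j$ is the class of a smooth $-1$-sphere and has $K_M\cdot e_j=-1$, so it is exceptional.

(2) Let $x_i$ be the component. The structure $\mathfrak s_x$ induces a spin$^c$ structure on $M_i$ with $c_1=-K_i+2x_i$, whose expected dimension is at least $d(x)$. A neighborhood of $S_i$ is a blow-up of Wahl plumbings and balls. By Lemma \ref{short} there is therefore a structure $\mathfrak s_A$ on $\tilde X$ of the same dimension which agrees with it away from $S_i$. By Theorem \ref{glue}, $A$ is a Gromov class. Comparing first Chern classes shows that $A$ projects to $x_i$.

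(3) We use Shokurov's argument. Count the exceptional divisors over $W_i$ of negative discrepancy. This number is finite and depends only on the singularities. Since $K_{W_i}\cdot C<0$, contracting $C$ strictly raises the discrepancy of every divisor over $y$, and $C$ itself acquires positive discrepancy. Since $K_{W_{i+1}}\cdot C^+>0$ in a flip, passing from $Y$ to $W_{i+1}$ raises these discrepancies again.

So the count never increases. It drops in a flip, because $C^+$ is counted for $W_i$ and not for $W_{i+1}$. By (1) there are at most $b_2(M)$ divisorial steps.
\end{proof}

\subsection{Running the Program}

\begin{prop}\label{run}
Suppose $\kappa(X)\ge0$ or $\kappa(M)\ge0$. Let $\cD_0\subset X$ be a divisor of spheres containing $D$. Then there are a blow-up $\tilde X$, a divisor of spheres $\cD$ containing the total transform of $\cD_0$, an adapted $J$, and steps $S_0,\dots,S_f$ such that
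\[
K_f\cdot C\ge0\quad\text{for every $J$-curve }C.
\]
Moreover $\kappa(M)\ge0$, the classes $e_1,\dots,e_s$ are all the exceptional classes of $M$, and $K_f=P_M$.
\end{prop}

\begin{proof}
Suppose that $S_0,\dots,S_i$ have been constructed, and choose an adapted $J$. If $K_i$ is non-negative on all $J$-curves, we stop. Otherwise let $C$ be a $J$-curve with $K_i\cdot C<0$. Then $C\notin S_i$. Its projection $n$ to $S_i^\perp$ is $C$ plus a non-negative combination of members of $S_i$.

We claim that $n^2<0$. Suppose not. Then $n\cdot C=n^2\ge0$, so $n$ is non-negative on every $J$-curve, and hence on every Gromov class of $\tilde X$. Also $n\cdot\tilde\omega>0$. If $\kappa(X)\ge0$, Lemma \ref{nef} gives $K_{\tilde X}\cdot n\ge0$. If $\kappa(M)\ge0$, regard $n$ as a class in $M$. It is non-negative on the Gromov classes of $M$ by Lemma \ref{steps}(2), so Lemma \ref{nef} gives $K_M\cdot n\ge0$. But
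\[
K_{\tilde X}\cdot n=K_M\cdot n=K_i\cdot C<0,
\]
which proves the claim.

Next we show that $C$ is an embedded sphere. Let $G_a$ be the divisors attached to $S_i$, and put $m_a=C\cdot G_a$ and $C'=C+\sum m_aG_a$. Then $C'^2\le n^2<0$. By \eqref{theta}, $K_{\tilde X}\cdot C'=K_i\cdot C-\Theta_i\cdot C<0$. Hence
\[
-2\ge C'^2+K_{\tilde X}\cdot C'=C^2+K_{\tilde X}\cdot C+\sum m_a(m_a-1).
\]
By the adjunction inequality, $C$ is an embedded sphere. Add it to $\cD$, if it is not already a component, and perform the step along $C$. The process stops by Lemma \ref{steps}(3).

At the end, $K_f$ is non-negative on every Gromov class of $\tilde X$. By Lemma \ref{steps}, $K_M\cdot x\ge0$ for every Gromov class $x$ of $M$ orthogonal to $e_1,\dots,e_s$. Blow down these exceptional classes symplectically. The resulting manifold has no Gromov class on which its canonical class is negative. It is therefore minimal, and it is not $\CP$ or an $S^2$-bundle. The remaining assertions follow.
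\end{proof}

If $D$ is empty, then every $W_i$ is smooth and every step is an ordinary blow-down, so $\tilde X=X$. This special case gives the following known fact.

\begin{cor}\label{Pnef}
If $\kappa(V)\ge0$, then $P_V$ is non-negative on every Gromov class of $V$ and on every component of a divisor of spheres in $V$.
\end{cor}

\subsection{Degenerating the Exceptional Spheres}

Fix the outcome of Proposition \ref{run}. To follow an exceptional sphere back through the flips, we realize all the steps in a single threefold.

\begin{prop}\label{degen}
Every exceptional class of $M$ is represented by an effective $\Q$-divisor $\varepsilon$ supported on $\cD$ with the following properties.
\begin{enumerate}
\item[(a)] It is the pull-back of an effective Weil divisor on $W_0$. At a Wahl point with parameters $(p,q)$, $p$ times this divisor is Cartier.
\item[(b)] Its coefficient on every component of $\cD$ not in $S_f$ is less than $1$.
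\end{enumerate}
\end{prop}

\begin{proof}
By Lemma \ref{patch}, a neighborhood of the image of $\cD$ in $W_0$ has a smoothing $\cW_0$ of the form \eqref{std} near the singular points. Apply Theorem \ref{flip} to the curves of the successive steps. Its outcome does not depend on the smoothing, so we obtain bimeromorphic maps
\[
\cW_0\dashrightarrow\cW_1\dashrightarrow\dots\dashrightarrow\cW_f
\]
of $\Q$-Gorenstein smoothings with central fibers $W_0,\dots,W_f$. They are isomorphisms near every point of the central fiber outside the image of $\cD$. On a fiber with $t\ne0$, the composite is a sequence of $s$ blow-downs.

Let $\cE_1,\dots,\cE_s$ be the effective Weil divisors on $\cW_0$, with no component in $W_0$, which cut out the total exceptional curves on these fibers. Their components are the transforms of the divisors contracted in the divisorial steps, and they meet $W_0$ inside the image of $\cD$. Near a Wahl point $\cW_0$ is $\mathbb C^3/\mu_p$, so $p\,\cE_j$ is Cartier there. Hence the pull-back $\varepsilon_j$ of $\cE_j|_{W_0}$ to $\tilde U$ satisfies (a).

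Replacing $\tilde U\subset\tilde X$ by a nearby fiber of $\cW_0$ gives $M$, and $\varepsilon_j$ represents the class of the $j$-th total exceptional curve. These are $s$ distinct classes of smooth $-1$-spheres on which $K_M$ is $-1$. By Proposition \ref{run} they are all the exceptional classes of $M$.

Let $\mathcal V$ be the normalized graph of $\cW_0\dashrightarrow\cW_f$, with projections $\alpha$ and $\beta$. With compatible choices of canonical divisors, put
\[
\mathcal G=\alpha^*\Bigl(K_{\cW_0}-\sum\cE_j\Bigr)-\beta^*K_{\cW_f}.
\]
This $\Q$-Cartier divisor is $\alpha$-exceptional, by the definition of the $\cE_j$. A curve $\gamma$ contracted by $\alpha$ is mapped by $\beta$ into the image of $\cD$ in $W_f$. Therefore
\[
-\mathcal G\cdot\gamma=K_{\cW_f}\cdot\beta_*\gamma\ge0,
\]
because $K_f$ is non-negative on the components of $\cD$.

The negativity lemma states that, for a proper bimeromorphic morphism $\alpha$ of normal complex spaces, an $\alpha$-exceptional $\Q$-Cartier divisor whose negative is $\alpha$-nef is effective \cite[Lemma 1.3]{Wa}. So $\mathcal G\ge0$.

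The surface $\tilde U$ maps to $\mathcal V$, and its image is not contained in the support of $\mathcal G$. By adjunction, $K_{\cW_i}|_{W_i}=K_{W_i}$. Pulling back $\mathcal G$ to $\tilde U$ therefore gives the inequality of divisors
\[
\sum\varepsilon_j\le\Delta_0-\Delta_f.
\]
On a component not in $S_f$, the coefficient of $\Delta_f$ is zero and that of $\Delta_0$ is less than $1$. This proves (b).
\end{proof}

\section{Minimality of Rational Blow-downs\label{min}}

\subsection{From Exceptional Classes to Balanced Families}

\begin{prop}\label{lift}
Suppose $\kappa(M)\ge0$. Every exceptional class $e$ of $M$ is the class $A^\perp$ of a balanced family with $k\le r+1$ and $w=k-1$.
\end{prop}

\begin{proof}
Run the program with $\cD_0=D$, and let $\varepsilon$ be the divisor of Proposition \ref{degen}. The minimal resolution $U$ of $W_0$ is an open subset of $X$ containing $D$, and $\varepsilon$ is pulled back from $U$. On $U$, write $\varepsilon$ as an effective integral divisor $F$, having no component in $D$, plus a rational combination of the spheres $D_j$ of $D$. Then $F^\perp=e$, and $F$ is balanced by Proposition \ref{degen}(a) and Lemma \ref{bal}.

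We first find an integral divisor $A$ on $U$ with
\begin{equation}\label{sandwich}
F\le A\le\varepsilon,\qquad d(A)=0.
\end{equation}
The argument is a form of Laufer's algorithm, compare \cite{N}. Since $d(e)=0$, Lemma \ref{short} shows that $d(F+z)$ has maximum $0$ over the integer combinations $z$ of the $D_j$. The maximum is attained finitely often. Choose a maximizer $A'=F+z$ with the least sum of coefficients. As $d(A'-D_j)=-2A'\cdot D_j-2$ must be negative, we have $A'\cdot D_j\ge0$ for all $j$.

Write $z=z^+-z^-$, with $z^\pm$ effective and without common components, and put $A=F+z^+$. This is the coefficientwise maximum of $A'$ and $F$. Both are non-negative on every $D_j$, hence so is $A$. A Wahl singularity is rational, so $(z^-)^2+K_X\cdot z^-\le0$ by Artin's criterion. Thus
\[
0=d(A')=d(A)-2A\cdot z^-+(z^-)^2+K_X\cdot z^-\le d(A),
\]
and $d(A)=0$. Finally, $\varepsilon-A$ is supported on $D$ and is non-positive on every $D_j$, so it is effective. This proves \eqref{sandwich}.

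Now pull $A$ back to $\tilde U$. It is integral, effective and at most $\varepsilon$. By Proposition \ref{degen}(b) it is supported on $S_f$. Using the divisors $G_a$ attached to $S_f$, write
\[
A=A_0+\sum c_aG_a,\qquad c_a\in\Z,
\]
where $A_0$ is the pull-back of an effective divisor on the Wahl chains of the minimal resolution of $W_f$. These chains are negative definite, and the canonical class is non-negative on their spheres. So $d(A_0)<0$ unless $A_0=0$. Since
\[
0=d(A)=d(A_0)-\sum c_a(c_a-1),
\]
we conclude that $A_0=0$ and that each $c_a$ is $0$ or $1$. Hence $A$ is a sum of $k$ pairwise orthogonal exceptional classes of $\tilde X$.

Let $G$ be the exceptional sphere of the last blow-up in $\tilde X\to X$. Then $A\cdot G=0$. So $G$ is not one of the $k$ classes, and by positivity it is orthogonal to each of them. For a generic almost complex structure making $G$ holomorphic, they are represented by disjoint spheres which miss $G$. They therefore descend to the blow-down of $G$. Repeating this, we obtain a balanced family in $X$ with class $A$ and $A^\perp=e$. From $K_M\cdot e=-1$ we get $w=k-1$.

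It remains to bound $k$. Put $u=e-A$, a combination of the $D_j$. The equality $d(A)=d(e)$ reads $u^2+K_X\cdot u=0$. Hence
\[
w=-\Delta\cdot u=K_X\cdot u=-u^2.
\]
Since $\Delta^2=-r$, the Cauchy--Schwarz inequality gives $w^2\le rw$. Thus $k=w+1\le r+1$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}

(1) If $M$ is minimal, it is $\CP$ or an $S^2$-bundle other than $\CP\#\bCP$, by \cite{Liu}. Conversely, $b_2(M)=1$ forces minimality. Suppose that $b_2(M)=2$ and $M$ is not minimal. Its blow-down has $b_2=1$, so its $K^2=9-4b_1$ is non-zero. The hypothesis then gives $K^2<0$ or $K\cdot\omega<0$ for the blow-down. So the blow-down is $\CP$, and $M\cong\CP\#\bCP$.

(2) A rational or ruled manifold has $b^+=1$ and contains a symplectic sphere of non-negative square. The canonical class is negative on this sphere, so it does not lie in the closed forward cone. This proves the first assertion.

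Now let $\kappa(M)\ge0$. If $M$ is not minimal, Proposition \ref{lift} gives a balanced family with $w<k$. Conversely, given such a family, $x=A^\perp$ is a Gromov class with $K_M\cdot x<0$ by Corollary \ref{descend}. As $P_M\cdot x\ge0$ by Corollary \ref{Pnef}, there is an exceptional class $e$ with $e\cdot x<0$. In particular $M$ is not minimal.

(3) By Proposition \ref{lift}, $\mathcal F$ contains every exceptional class. Suppose that $e$ is exceptional, $y\in\mathcal F$, and $e\cdot y<0$. Choose a compatible $J$ making an exceptional sphere in the class $e$ holomorphic. This sphere is a component of any representative of the Gromov class $y$. So either $y=e$, or $y$ has larger area than $e$.

It follows that every exceptional class satisfies the stated condition. If $x\in\mathcal F$ is not exceptional, the proof of (2) gives an exceptional class $e$ with $e\cdot x<0$. Then $e\in\mathcal F$ has smaller area than $x$, so $x$ violates the condition. \qed

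\section{Kodaira Dimension\label{kodsec}}

\begin{proof}[Proof of Theorem \ref{kod}]
The inequality $\kappa(M)\ge\kappa(X)$ is trivial if $\kappa(X)=-\infty$. So let $\kappa(X)\ge0$ and run the program. By Proposition \ref{run}, $\kappa(M)\ge0$ and $P_M=K_f$. Write $P=P_{\tilde X}$ for the canonical class of $X_{\min}$. By \eqref{theta},
\[
K_f=P+R,\qquad R=\Theta_f+\sum E,
\]
where $E$ runs over the exceptional classes of $\tilde X$ other than the $G_a$ attached to $S_f$.

The class $R$ is a non-negative combination of $J$-curves, so $K_f\cdot R\ge0$ and $R\cdot\tilde\omega\ge0$. By Corollary \ref{Pnef}, $P\cdot R=P\cdot\Theta_f\ge0$. Therefore
\[
K_f^2-P^2=(K_f+P)\cdot R\ge0,\qquad K_f\cdot\tilde\omega\ge P\cdot\tilde\omega.
\]
The first inequality says that $K_{M_{\min}}^2\ge K_{X_{\min}}^2$, and it settles the case $\kappa(X)=2$. The second shows that $P\ne0$ implies $K_f\ne0$, which settles the case $\kappa(X)=1$.

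Finally let $\kappa(M)=0$, with $X$ arbitrary. Run the program, so that $K_f=0$. Blow down spheres of $S_f$ symplectically until only the Wahl chains of $W_f$ remain. This gives a symplectic manifold $X_f$ whose rational blow-down along these chains is $M_f$, and the canonical class of $M_f$ is torsion. Recall that $M$ is diffeomorphic to a blow-up of $M_f$.

If there are no chains, then $M_f=X_f$ is the minimal model of $X$, and $\kappa(X)=0$. Otherwise we use that a torsion canonical class has order at most $2$ \cite{L1}. Its restriction to the boundary of each rational ball has order $p$, so every chain is a single $-4$-sphere. Blowing these down one at a time, we see that $M_f$ is a minimal manifold of Kodaira dimension $0$ obtained by the rational blow-down of one $-4$-sphere. By \cite{D2}, it is diffeomorphic to the Enriques surface.
\end{proof}

\begin{remark}
The results also apply when the resolution configuration of any quotient singularity is replaced by the Milnor fiber of any of its smoothings. By \cite{KSB,BC}, such a surgery amounts to blowing up nodes of the configuration and then rationally blowing down disjoint Wahl chains. In particular it does not decrease $\kappa$.

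We do not treat rational blow-downs of non-linear plumbings, or general star surgeries \cite{KS}. The corresponding singularities need not be quotient singularities, so Theorem \ref{flip} is not available for them.
\end{remark}

\begin{thebibliography}{HTU}

\bibitem[BC]{BC} Behnke, K.; Christophersen, J. A. {\it M-resolutions and deformations of quotient singularities.} Amer. J. Math. 116 (1994).

\bibitem[CPS]{CPS} Choi, H.; Park, H.; Shin, D. {\it Symplectic fillings of quotient surface singularities and minimal model program.} arXiv:1811.07373.

\bibitem[D1]{D1} Dorfmeister, J. G. {\it Minimality of symplectic fiber sums along spheres.} Asian J. Math. 17 (2013).

\bibitem[D2]{D2} Dorfmeister, J. G. {\it Kodaira dimension of fiber sums along spheres.} arXiv:1008.4447.

\bibitem[EU]{EU} Evans, J. D.; Urz\'ua, G. {\it Antiflips, mutations, and unbounded symplectic embeddings of rational homology balls.} arXiv:1807.06073.

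\bibitem[FS]{FS} Fintushel, R.; Stern, R. J. {\it Rational blowdowns of smooth $4$-manifolds.} J. Differential Geom. 46 (1997).

\bibitem[G]{G} Gompf, R. E. {\it A new construction of symplectic manifolds.} Ann. of Math. 142 (1995).

\bibitem[HTU]{HTU} Hacking, P.; Tevelev, J.; Urz\'ua, G. {\it Flipping surfaces.} J. Algebraic Geom. 26 (2017); arXiv:1310.1580.

\bibitem[KS]{KS} Karakurt, \c C.; Starkston, L. {\it Surgery along star shaped plumbings and exotic smooth structures on $4$-manifolds.} arXiv:1402.0801.

\bibitem[KM]{KM} Koll\'ar, J.; Mori, S. {\it Classification of three-dimensional flips.} J. Amer. Math. Soc. 5 (1992).

\bibitem[KSB]{KSB} Koll\'ar, J.; Shepherd-Barron, N. I. {\it Threefolds and deformations of surface singularities.} Invent. Math. 91 (1988).

\bibitem[L0]{L0} Li, T.-J. {\it Smoothly embedded spheres in symplectic $4$-manifolds.} Proc. Amer. Math. Soc. 127 (1999).

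\bibitem[L1]{L1} Li, T.-J. {\it Symplectic $4$-manifolds with Kodaira dimension zero.} J. Differential Geom. 74 (2006).

\bibitem[L2]{L2} Li, T.-J. {\it Kodaira dimension in low dimensional topology.} arXiv:1511.04831.

\bibitem[LL1]{LL1} Li, T.-J.; Liu, A.-K. {\it The equivalence between SW and Gr in the case where $b^+=1$.} Int. Math. Res. Not. (1999).

\bibitem[LL2]{LL2} Li, T.-J.; Liu, A.-K. {\it Uniqueness of symplectic canonical class, surface cone and symplectic cone of $4$-manifolds with $b^+=1$.} J. Differential Geom. 58 (2001).

\bibitem[LU]{LU} Li, T.-J.; Usher, M. {\it Symplectic forms and surfaces of negative square.} J. Symplectic Geom. 4 (2006).

\bibitem[Liu]{Liu} Liu, A.-K. {\it Some new applications of general wall crossing formula, Gompf's conjecture and its applications.} Math. Res. Lett. 3 (1996).

\bibitem[Mc]{Mc} McDuff, D. {\it Immersed spheres in symplectic $4$-manifolds.} Ann. Inst. Fourier 42 (1992).

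\bibitem[Mi]{Mi} Michalogiorgaki, M. {\it Rational blow-down along Wahl type plumbing trees of spheres.} arXiv:math/0607608.

\bibitem[Mo]{Mo} Mori, S. {\it On semistable extremal neighborhoods.} Adv. Stud. Pure Math. 35 (2002).

\bibitem[N]{N} N\'emethi, A. {\it On the Ozsv\'ath--Szab\'o invariant of negative definite plumbed $3$-manifolds.} Geom. Topol. 9 (2005).

\bibitem[OS1]{OS1} Ozsv\'ath, P.; Szab\'o, Z. {\it Absolutely graded Floer homologies and intersection forms for four-manifolds with boundary.} Adv. Math. 173 (2003).

\bibitem[OS2]{OS2} Ozsv\'ath, P.; Szab\'o, Z. {\it On the Floer homology of plumbed three-manifolds.} Geom. Topol. 7 (2003).

\bibitem[PS]{PS} Park, H.; Shin, D. {\it Symplectic rational blow-ups on rational $4$-manifolds.} arXiv:2111.07501.

\bibitem[P]{P} Park, J. {\it Seiberg--Witten invariants of generalised rational blow-downs.} Bull. Austral. Math. Soc. 56 (1997).

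\bibitem[Sy]{Sy} Symington, M. {\it Generalized symplectic rational blowdowns.} Algebr. Geom. Topol. 1 (2001).

\bibitem[T]{T} Taubes, C. H. {\it Seiberg Witten and Gromov invariants for symplectic $4$-manifolds.} International Press, 2000.

\bibitem[Ur]{Ur} Urz\'ua, G. {\it Identifying neighbors of stable surfaces.} arXiv:1310.4353.

\bibitem[UV]{UV} Urz\'ua, G.; Vilches, N. {\it On wormholes in the moduli space of surfaces.} arXiv:2102.02177.

\bibitem[Us]{Us} Usher, M. {\it Minimality and symplectic sums.} Int. Math. Res. Not. (2006), Art. ID 49857.

\bibitem[Wa]{Wa} Wang, J. {\it On the Iitaka conjecture $C_{n,m}$ for K\"ahler fibre spaces.} Ann. Fac. Sci. Toulouse Math. 30 (2021).

\end{thebibliography}
\end{document}
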